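\documentclass[11pt,leqno,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Ec}{\widehat{\mathrm{E}}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\AOS}{\mathrm{AOS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ranking}{\textsc{Ranking}}

\title{Online Bipartite Matching with a Sample:\\ Beating $1-1/e$ at Every Sampling Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online bipartite matching when the graph and the arrival order are adversarial, but each online vertex is moved to a sample, which the algorithm sees in advance, independently with probability $p$. Kaplan, Naori and Raz asked whether a sample makes it possible to beat the ratio $1-1/e$ of Karp, Vazirani and Vazirani. We show that it does, for every $p>0$. We give an efficient randomized algorithm with competitive-ratio $1-1/e+\Omega(p^2)$. It allows vertex weights, needs no assumption on degrees or capacities, and works against an adversary who sees the sample before choosing the order. It also gives a single-sample prophet inequality with ratio above $1-1/e$ for vertex-weighted matching. For fractional allocation, including AdWords and edge-weighted matching with free disposal, we obtain $1-1/e+\Omega(p)$.

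We then consider unweighted matching with an arrival order that is fixed before the sample is drawn. Here we determine the value of a sample for fractional algorithms: the optimal competitive-ratio is $1-1/e+\Theta(\sqrt p)$. For integral algorithms, the optimal gain over $1-1/e$ is between $\Omega(p^{2/3})$ and $O(\sqrt p)$.
\end{abstract}

\section{Introduction}

We study online bipartite matching with one-sided vertex arrivals. In the worst-case model, the \Ranking{} algorithm of Karp et al.~\cite{KVV} is $(1-1/e)$-competitive, and no algorithm does better, even if it may match fractionally. The same ratio is optimal with weights on the offline vertices~\cite{AGKM}. A large part of the later literature asks which assumptions allow a better ratio. The standard answers are a uniformly random arrival order, or vertices drawn from known distributions.

The adversarial-order model with a sample~\cite{KNR20,CCFOT}, denoted $\AOS p$, makes neither assumption. An adversary chooses the graph. Each of its online vertices is moved to a history set with probability $p$, and this set is shown to the algorithm. The other vertices then arrive in an order that the adversary chooses after seeing the history set. Kaplan et al.~\cite{KNR22} analyzed edge-weighted matching in this model and obtained ratios up to $1/4$. They ended with the question of whether, in the unweighted problem, a sample can take us beyond $1-1/e$.

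The difficulty is that every offline vertex has unit capacity. When $p$ is small, a maximum matching of the sample touches only a small part of the offline side, and none of the sampled vertices will ever arrive. Moreover, the analysis of \Ranking{} is tight, so every deviation from it has to be paid for.

\subsection{Our Contribution}

We answer the question of Kaplan et al.\ positively, for every sampling probability. Table~\ref{tab} lists our bounds on the amount by which the optimal competitive-ratio exceeds $1-1/e$.

\begin{table}[h]
\centering
\begin{tabular}{l|c|c}
 & order may depend on the sample & order fixed in advance\\ \hline
integral algorithms & $\Omega(p^2)$ (Theorem~\ref{thm:int}) & $\Omega(p^{2/3})$ (Theorem~\ref{thm:obl})\\
fractional algorithms & $\Omega(p)$ (Theorem~\ref{thm:frac}) & $\Omega(\sqrt p)$ (Theorem~\ref{thm:obl})\\ \hline
upper-bound for both & \multicolumn{2}{c}{$4\sqrt p$ (Theorem~\ref{thm:upper})}
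\end{tabular}
\caption{The gain over $1-1/e$ from a sample of rate $p$.}\label{tab}
\end{table}

Theorem~\ref{thm:int} allows vertex weights. It also holds, with a constant gain, for single-sample prophet inequalities~\cite{AKW} and in the two-faced model~\cite{KNR22}. Theorem~\ref{thm:frac} applies to a general allocation problem that includes fractional AdWords and fractional edge-weighted matching with free disposal. Theorem~\ref{thm:obl} concerns unweighted matching, and its fractional bound is tight up to a constant factor. For small $p$ its gains are larger than $p$. Hence, we beat $1-1/e$ even against the maximum matching of the entire graph, although the sampled vertices are never matched.

The constants in our lower bounds are extremely small, and we make no attempt to optimize them. Our algorithms need to know $p$.

Our approach is to predict only a part of the future. The sample says little about a matching, but it does predict the loads of a fractional assignment that is \emph{spread}, meaning that every entry is small. We prove that whenever \Ranking{} is close to $1-1/e$, its own matching probabilities form a large assignment of this kind (Lemma~\ref{lem:stable}). So the instances on which \Ranking{} needs help are ones on which there is something to learn.

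To use the prediction, we view the offline vertices as goods with prices between $1/e$ and $1$. We divert a small fraction of the online vertices to a spread assignment. For each unit of diverted demand that the sample predicts at an offline vertex, we raise the price of one unit of its supply from about $1/e$ to about $1$. If the vertex does not sell out, the diverted demand uses capacity that would have been wasted. If it does sell out, the repriced unit earns the higher price. Either way we gain about $1-1/e$ per unit. This turns out to be more than the utility that the diverted vertices give up.

\subsection{Related Work}

Feldman et al.~\cite{FMMM} first surpassed $1-1/e$ for i.i.d.\ arrivals from a known distribution, and D\"utting et al.~\cite{DFM} recently found the optimal ratio for unweighted Poisson arrivals. For known non-identical distributions, the barrier was broken by Tang et al.~\cite{TWW} (see also~\cite{CHS}). In the random-order model it was broken in~\cite{KMT,MY}, and with vertex weights in~\cite{HTWZ}. None of these results covers an unknown input that arrives in adversarial order.

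Sample-based algorithms for adversarial order fall into two groups. The first handles arbitrary online weights, where no ratio above $1/2$ is possible. It includes results for matching~\cite{KP,KNR22}, combinatorial auctions~\cite{DKLRS,CD} and matroids~\cite{ABHHMS}. The second obtains near-optimal allocations when capacities are large~\cite{GSW,FSW}. To the best of our knowledge, no ratio above $1-1/e$ was known for unit-capacity matching in the $\AOS p$ model, or from a single sample of non-identical distributions.

Closest in spirit are the semi-online model of Kumar et al.~\cite{KPSSV} and the model of Esfandiari et al.~\cite{EKM}. There, a part of the input that will actually arrive is known, exactly or in distribution, and this improves on $1-1/e$. Algorithms that combine worst-case prices with external advice appear in~\cite{MNS,CJS}. In our setting the advice must be built from vertices that do not arrive.

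We use several known techniques. Our analysis starts from the primal-dual proof of Devanur et al.~\cite{DJK}, in the language of prices and utilities of Eden et al.~\cite{EFFS}. Our fractional algorithm modifies the water-filling method~\cite{KalP,MSVV,FKMMP}. Treating an online vertex as a greedy algorithm on the sample would treat it goes back to Korula and P\'al~\cite{KP}, and the sequential form that we use is close to those in~\cite{DKLRS,CD}.

\subsection{Organization of the Paper}

Section~\ref{sec:learn} defines the models, describes what we learn from the sample, and gives a sufficient condition for beating $1-1/e$. Sections~\ref{sec:int} and~\ref{sec:frac} verify this condition for an integral algorithm and a fractional one. Section~\ref{sec:obl} gives the stronger bounds for fixed arrival orders and the upper-bound.

\section{Learning from the Sample}\label{sec:learn}

We begin with the problems. A set $R$ of offline vertices with weights $w_r>0$ is known upfront. In \emph{vertex-weighted matching}, each online vertex $u$ reveals its neighborhood $N(u)\subseteq R$, and the algorithm irrevocably matches it to an unmatched neighbor or discards it. The value $\ALG$ is the total weight of the matched offline vertices. In the unweighted problem, $w\equiv1$.

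In \emph{fractional allocation}, $u$ reveals a down-closed polytope $K_u\subseteq\mathbb R_{\ge0}^R$, and the algorithm irrevocably picks $\xi_u\in K_u$. The value is $\sum_r w_r\min\{1,\sum_u\xi_{ur}\}$. Fractional matching is the case in which $K_u$ consists of the vectors that are supported on $N(u)$ and have sum at most $1$. We use this polytope in the integral problem as well.

Let $O$ be the set of vertices that arrive online. A \emph{solution} is a family $x=(x_u)_{u\in O}$ with $x_u\in K_u$, whose loads $\bar x_r=\sum_u x_{ur}$ are at most $1$. For a solution $x$ we write
\[
X=\sum_r w_r\bar x_r,\qquad Q=\sum_{u,r}w_rx_{ur}^2 .
\]
$\OPT$ is the maximum of $X$ over all solutions, and $x^*$ is a solution that attains it. For matching we take $x^*$ to be integral. An algorithm is $c$-competitive if $\E[\ALG]\ge c\,\E[\OPT]$ on every instance.

In the $\AOS p$ model, with $0<p<1$, an adversary fixes a set $L$ of vertices. Each joins the sample $H$ independently with probability $p$. The algorithm receives $p$ and $H$, and then $O=L\setminus H$ arrives in an order that may depend on $H$. We work with a more general definition, in which a vertex with $K_u=\{0\}$ is called \emph{empty}.

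\begin{definition}[$\rho$-sample]
Let $\rho\in(0,1]$. There are independent random pairs of vertices $(v_i,u_i)$, $i=1,\dots,n$, such that $\Pr[v_i\in\mathcal S]=\rho\Pr[u_i\in\mathcal S]$ for every set $\mathcal S$ of non-empty vertices. The algorithm receives $\rho$ and the set $H$ of non-empty $v_i$'s. The set $O$ of non-empty $u_i$'s then arrives in an adversarial order, which may depend on $H$ and $O$. Each vertex is presented with its index $i$. We call $H$, $O$ and the order the \emph{input}. The coins of the algorithm are independent of the input.
\end{definition}

In a single-sample prophet inequality, $v_i$ and $u_i$ are independent draws from one distribution. In the two-faced model, they are two fixed vertices in random order. Both give a $1$-sample. The $\AOS p$ model with $p\le1/2$ gives $\rho=p/(1-p)$, where one member of each pair is empty. For $p>1/2$ we keep each sampled vertex with probability $(1-p)/p$, as in~\cite{KNR22}, and get $\rho=1$. In both cases $\rho\ge p$.

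We only use the relative order of the indices. In the $\AOS p$ model, the algorithm creates this order by giving every vertex an independent uniform key in $[0,1]$, and we condition on the keys.

\subsection{Proposals and Forecasts}

Throughout, $\Gamma=1-1/e$ and $\delta=10^{-3}$. Our algorithms have two parameters, an integer $D$ and a number $\eps>0$. We put $\gamma=1/(\rho D)$ and $\eta=\eps\gamma$, and always choose the parameters so that
\begin{equation}\label{eq:par}
D\ge\delta^{-4},\qquad \eps\le\delta^3/D,\qquad \eta\le\delta^2 .
\end{equation}

Every vertex $v$, sampled or online, gets a \emph{proposal} $z_v\in K_v$, defined inductively over the indices. An offline vertex $r$ is \emph{closed} at index $i$ if the sampled vertices $v$ of index less than $i$ satisfy $\frac1\rho\sum_v z_{vr}\ge1/\delta$. Otherwise it is \emph{open}. The proposal of a vertex $v$ of index $i$ maximizes $\sum_r w_rz_r$ over the vectors $z\in K_v\cap[0,1/D]^R$ that are supported on vertices open at index $i$. Ties are broken by a fixed rule.

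For matching, $v$ simply puts $1/D$ on each of its $D$ heaviest open neighbors, or on all of them if there are fewer. Here ties are broken by a fixed order on $R$. Note that the proposal of an online vertex can be computed when it arrives.

The \emph{forecast} of $r$, the \emph{demand} of $r$, and the total weight of the demands are
\[
h_r=\frac1\rho\sum_{v\in H}z_{vr},\qquad n_r=\sum_{u\in O}z_{ur},\qquad W=\sum_r w_rn_r .
\]
We also write $s_r=\eps h_r$ and $o_r=\eps n_r$. The number $s_r$ is known before the first arrival. Since $h_r\le1/\delta+\gamma$, we have $s_r\le2\delta^2$.

\begin{lemma}\label{lem:forecast}
For every $r$, we have $\E[h_r]=\E[n_r]$, $\E[(n_r-h_r)^2]\le2\gamma\,\E[n_r]$ and $\E[o_r^2]\le8\delta^2\,\E[o_r]$.
\end{lemma}

\begin{proof}
Condition on the pairs of index less than $i$. This fixes the map from a vertex of index $i$ to its proposal, and the empty vertex is mapped to $0$. So $z_{v_ir}/\rho$ and $z_{u_ir}$ have the same conditional mean $\mu_i$. Both lie in $[0,\gamma]$, and hence their difference has conditional second moment at most $2\gamma\mu_i$. Thus $n_r-h_r$ is a sum of martingale differences, and the first two claims follow. Finally,
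\[
\E[o_r^2]\le2\E[(o_r-s_r)^2]+2\E[s_r^2]\le(4\eta+4\delta^2)\E[o_r]\le 8\delta^2\E[o_r].\qedhere
\]
\end{proof}

Next, we show that the proposals are nearly as heavy as any spread solution.

\begin{lemma}\label{lem:spread}
Let $x$ be a solution that may depend on the entire input. Then $(1+\delta)\E[W]\ge\E[X-DQ/4]$.
\end{lemma}

\begin{proof}
Let $F=\{r:h_r\ge1/\delta\}$. Vertices outside $F$ are open at every index. So the vector with entries $\min\{x_{ur},1/D\}$ outside $F$, and $0$ on $F$, is a candidate for the proposal of $u$. Since $\min\{t,1/D\}\ge t-Dt^2/4$ and $\bar x_r\le1$,
\[
W\ge X-DQ/4-\sum_{r\in F}w_r\ge X-DQ/4-\delta\sum_rw_rh_r .
\]
Now take expectations and use Lemma~\ref{lem:forecast}.
\end{proof}

\subsection{From Forecasts to Prices}

Let $g(y)=e^{y-1}$ and $J(y)=\int_0^yg=g(y)-1/e$. In the classical analysis, the unit supply of $r$ is spread uniformly over the \emph{levels} $y\in[0,1]$, and the price at level $y$ is $w_rg(y)$. We take the supply in $[0,s_r]$ and spread it uniformly over $[1-\delta,1]$. The supply up to level $y\in[s_r,1]$ is then
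\[
\Phi_r(y)=y-s_r+s_rf(y),\qquad\text{where } f(y)=\max\{0,\,1-(1-y)/\delta\}.
\]
The function $\Phi_r$ increases from $0$ to $1$ with slope between $1$ and $2$, and $f(y)\le\Phi_r(y)\le y$. We have $g\ge1-\delta$ on $[1-\delta,1]$ and $J(s_r)\le s_r/e+\delta s_r$. Therefore, for every $\ell\in[s_r,1]$,
\begin{equation}\label{eq:rev}
\int_{s_r}^{\ell}g\,d\Phi_r\ \ge\ J(\ell)-J(s_r)+(1-\delta)s_rf(\ell)\ \ge\ J(\ell)+s_rf(\ell)-s_r/e-2\delta s_r .
\end{equation}

We write $\Ec$ for the expectation over the coins of the algorithm when the input is fixed. The following definition collects what we need from an algorithm.

\begin{definition}[well-priced]\label{def:wp}
Suppose that for every input we associate with the algorithm a solution $x$ and random levels $\ell_r\in[s_r,1]$, such that $\bar x_r=\Ec[\Phi_r(\ell_r)]$. Define
\[
f_r=\Ec[f(\ell_r)],\quad \beta_r=w_r\,\Ec\Big[\int_{s_r}^{\ell_r}g\,d\Phi_r\Big],\quad U=X-\sum_r\beta_r,\quad V=\sum_r\bar x^*_rw_r\,\Ec[1-g(\ell_r)] .
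\]
The algorithm is \emph{well-priced} if, for every input,
\begin{align}
U&\ge V-\eps U+\eps DQ-\delta\eps\,\OPT,\label{eq:P1}\\
\Ec[\ALG]&\ge X+\sum_rw_r\big((1-f_r)o_r-5\delta o_r-o_r^2/\delta\big).\label{eq:P2}
\end{align}
\end{definition}

Here $x$ is the part of the output that is bought at the posted prices, $\beta_r$ is the revenue of $r$, and $U$ is the total utility of the buyers. Inequality~\eqref{eq:P1} is the usual dual feasibility condition, with a cost for diverting vertices and a bonus when $x$ is not spread. Inequality~\eqref{eq:P2} says that diverted demand is collected at vertices that do not sell out.

The remaining danger is that the vertices that sell out are those whose demand exceeds the forecast. We measure this by
\[
\Psi=\sum_rw_rf_r(n_r-h_r).
\]

\begin{lemma}\label{lem:main}
If an algorithm is well-priced and $\E[\Psi]\le4\delta\,\E[\OPT+W]$, then $\E[\ALG]\ge(\Gamma+\eps/20)\,\E[\OPT]$.
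\end{lemma}

\begin{proof}
Fix the input, and let $B=\sum_r(1-\bar x_r^*)w_r\Ec[J(\ell_r)]\ge0$. Since $1-g+J=\Gamma$,
\begin{equation}\label{eq:id}
V+\sum_r\bar x^*_rw_r\Ec[J(\ell_r)]=\Gamma\,\OPT .
\end{equation}

We first bound $X$ from below. By~\eqref{eq:P1} and $U\le X\le\OPT$, we have $U\ge V-2\eps\,\OPT$. By~\eqref{eq:rev}, $\beta_r\ge\bar x_r^*\beta_r\ge\bar x_r^*w_r(\Ec[J(\ell_r)]-s_r)$. Hence
\begin{equation}\label{eq:X}
X\ge(\Gamma-2\eps-2\delta^2)\OPT\ge0.62\,\OPT .
\end{equation}

Next we bound $U$ from above. Since $\Phi_r(y)\le y$ and $J$ is convex and increasing, both $\beta_r$ and $w_r\Ec[J(\ell_r)]$ are at least $w_rJ(\bar x_r)$. For $t\ge0$ we have $2J(t)\ge2t/e\ge0.7t$. We also have $J(t)\ge0.7t-0.12$, because the minimum of $J(t)-0.7t$ is $-1/e-0.7\ln0.7>-0.119$. A convex combination of these two bounds gives
\[
t-J(t)\le0.3t+0.12\,\bar x_r^*+(1-\bar x_r^*)J(t).
\]
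We set $t=\bar x_r$, multiply by $w_r$ and sum over $r$, and get
\begin{equation}\label{eq:U}
U\le0.3X+0.12\,\OPT+B .
\end{equation}

Now substitute $X=U+\sum_r\beta_r$ in~\eqref{eq:P2}, and apply~\eqref{eq:P1}, \eqref{eq:rev} and~\eqref{eq:id}. This gives
\[
\Ec[\ALG]\ge\Gamma\,\OPT+B+\eps(DQ-U-\delta\,\OPT)+Z,
\]
where $Z=\sum_rw_r(o_r-s_r/e-5\delta o_r-2\delta s_r-o_r^2/\delta)-\eps\Psi$. By Lemma~\ref{lem:forecast} and the assumption on $\Psi$,
\[
\E[Z]\ge\eps(\Gamma-19\delta)\E[W]-4\delta\eps\,\E[\OPT]\ge\eps\,\E\big[0.61(X-DQ/4)-4\delta\,\OPT\big].
\]
The second step uses $\Gamma-19\delta\ge0.61(1+\delta)$ and Lemma~\ref{lem:spread}. After applying~\eqref{eq:U}, the coefficients of $B$ and $Q$ are non-negative, so
\[
\E[\ALG]\ge\Gamma\,\E[\OPT]+\eps\,\E\big[0.31X-(0.12+5\delta)\OPT\big].
\]
By~\eqref{eq:X}, the last term is at least $0.06\,\eps\,\E[\OPT]$.
\end{proof}

When the proposals are spread enough, the condition on $\Psi$ holds for any arrival order.

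\begin{lemma}\label{lem:aware}
If $\gamma\le\delta^2$, then every well-priced algorithm is $(\Gamma+\eps/20)$-competitive with a $\rho$-sample.
\end{lemma}

\begin{proof}
We have $f_r(n_r-h_r)\le\delta f_r^2+(n_r-h_r)^2/(4\delta)$ and $f_r^2\le f_r\le\bar x_r$. By Lemma~\ref{lem:forecast}, $\E[\Psi]\le\delta\,\E[\OPT]+\frac{\gamma}{2\delta}\E[W]$. So Lemma~\ref{lem:main} applies.
\end{proof}

\section{Vertex-Weighted Matching in the AOS\texorpdfstring{$p$}{p} Model}\label{sec:int}

Algorithm~\ref{alg:int} diverts each online vertex with probability $\eps$, and simulates \Ranking{} on the others with ranks drawn according to the functions $\Phi_r$. We write $\psi_r(y)=w_r(1-g(y))$ for the utility of buying $r$ at rank $y$. A diverted vertex follows its proposal, but only toward vertices of very high rank.

\begin{algorithm}[h]
\caption{Sample-Based Ranking}\label{alg:int}
Compute $s_r$ from $H$, and draw independent ranks $y_r\in[s_r,1]$ with distribution functions $\Phi_r$\;
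$A\leftarrow R$\tcp*{the available vertices}
\For{each arriving vertex $u$}{
Divert $u$ independently with probability $\eps$\;
\eIf{$u$ is not diverted}{
If $N(u)\cap A\ne\emptyset$, then $u$ \emph{takes} the $r\in N(u)\cap A$ with the largest $\psi_r(y_r)$, and $r$ leaves $A$\;}{
$q_{ur}\leftarrow(1-\delta)z_{ur}/(\delta+s_r)$ if $y_r>1-\delta$, and $q_{ur}\leftarrow0$ otherwise\;
If $\sum_rq_{ur}\le1$, then $u$ \emph{picks} at most one vertex, each $r$ with probability $q_{ur}$\;}
If $u$ took or picked a vertex that is still unmatched, match $u$ to it\;
}
\end{algorithm}

Picking a vertex does not remove it from $A$, so the picks do not affect the simulation. An offline vertex ends up matched if and only if it is taken or picked. We ignore ties between utilities, which have probability zero. We start with a standard property of \Ranking.

\begin{lemma}\label{lem:mono}
Fix the ranks and the diversions. Deleting an offline vertex can only shrink the available set at any time, and by at most one element. Deleting or diverting an online vertex can only enlarge it, and by at most one element.
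\end{lemma}

\begin{proof}
Suppose that two runs have available sets $A'\subseteq A$ with $|A\setminus A'|\le1$, and process the same vertex. If it takes nothing from $A$, it takes nothing from $A'$. If its choice in $A$ belongs to $A'$, it makes the same choice in $A'$. Otherwise, the first set becomes $A'$ and the second loses at most one element. In all cases the relation is preserved.
\end{proof}

Fix the input, and let $x_{ur}$ be the probability that $u$ takes $r$. Then $x$ is a solution. Let $\alpha_u$ be the largest utility of an available neighbor when $u$ arrives, or $0$ if there is none. It is defined whether or not $u$ is diverted. Let $\alpha_u^{-r}$ be the same quantity in the run without $r$. By Lemma~\ref{lem:mono}, $\alpha_u^{-r}\le\alpha_u$. Define the level $\ell_r\in[s_r,1]$ by
\begin{equation}\label{eq:level}
\psi_r(\ell_r)=\min\Big(\{\psi_r(s_r)\}\cup\{\alpha_v^{-r}: v\text{ is a non-diverted online neighbor of }r\}\Big).
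\end{equation}
The runs with and without $r$ agree until $r$ is taken. So $r$ is taken if and only if $y_r<\ell_r$. As $\ell_r$ is independent of $y_r$, we get that $\bar x_r=\Ec[\Phi_r(\ell_r)]$ and that $\beta_r$ is the expected price paid for $r$. Consequently, $U=(1-\eps)\sum_u\Ec[\alpha_u]$.

Suppose that $x^*$ matches $u$ to $r$. We call $r$ the \emph{partner} of $u$. Let $a_u=\alpha_u^{-r}$, and let $\tau_u$ be the minimum in~\eqref{eq:level} restricted to the vertices $v$ that arrive before $u$. If $u$ has no partner, let $a_u=\tau_u=0$. None of $\alpha_u$, $a_u$ and $\tau_u$ depends on whether $u$ is diverted. We define the non-negative quantities
\[
\sigma_u=\alpha_u-\min\{\tau_u,a_u\},\qquad d_u=(\tau_u-\alpha_u)^+,\qquad S=\sum_u\Ec[\sigma_u],\qquad T=\sum_u\Ec[d_u].
\]
The classical analysis only uses $S\ge0$. The next lemma shows that if $S$ is small, then $x$ is spread.

\begin{lemma}\label{lem:stable}
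$T\le\sqrt{2S\cdot\OPT}$ and $Q\le32e\,(S+T)$.
\end{lemma}

\begin{proof}
Let $r$ be the partner of $u$, and fix all coins except $y_r$. This fixes $a_u$ and $\tau_u$. If $a_u<\psi_r(y_r)<\tau_u$, then $r$ is not taken before $u$ arrives, $\alpha_u=\psi_r(y_r)$, and $\sigma_u=\psi_r(y_r)-a_u$. We have $\psi_r(1)=0\le a_u$, $\tau_u\le\psi_r(s_r)$ and $|\psi_r'|\le w_r$. Also, $y_r$ has density at least $1$ on $[s_r,1]$. So the conditional expectation of $\sigma_u$ is at least $((\tau_u-a_u)^+)^2/(2w_r)$. Since $d_u\le(\tau_u-a_u)^+$, Jensen's inequality gives $\Ec[d_u]\le(2w_r\Ec[\sigma_u])^{1/2}$. Vertices without a partner have $d_u=0$, and the first claim follows from the Cauchy--Schwarz inequality.

For the second claim, fix any $u$ and $r\in N(u)$, and all coins except $y_r$. Let $I\subseteq[s_r,1]$ be the set of values of $y_r$ for which $r$ is the best available neighbor when $u$ arrives. Let $c_1=\alpha_u^{-r}$. If $u$ has a partner other than $r$, let $c_2$ be the value that $\tau_u$ takes when $r$ is deleted from the graph. Otherwise let $c_2=c_1$. Neither number depends on $y_r$. We claim that
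\begin{equation}\label{eq:two}
\sigma_u+d_u\ge\min\big\{|\psi_r(y_r)-c_1|,\ |\psi_r(y_r)-c_2|\big\}\qquad\text{for all }y_r\in I.
\end{equation}
For $y_r\in I$ we have $\alpha_u=\psi_r(y_r)\ge c_1$. Moreover, $r$ has not been taken, so $c_1$ is the best utility among the other available neighbors of $u$ (or $0$). There are three cases.
\begin{enumerate}
\item The vertex $u$ has no partner. Then $\sigma_u=\alpha_u\ge\alpha_u-c_1$.
\item Its partner is $r'$, and in the run without $r'$ the vertex $r$ is not available when $u$ arrives. This includes the case $r'=r$. By Lemma~\ref{lem:mono}, $a_u\le c_1$, and again $\sigma_u\ge\alpha_u-c_1$.
\item Its partner is $r'$, and in the run without $r'$ the vertex $r$ is available when $u$ arrives. Up to that time, this run agrees with the run without both $r$ and $r'$, and every non-diverted vertex gets the same utility in the two runs. Thus $\tau_u=c_2$, and
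\[
\sigma_u+d_u\ge(\alpha_u-\tau_u)^++(\tau_u-\alpha_u)^+=|\alpha_u-c_2|.
\]
\end{enumerate}
This proves~\eqref{eq:two}.

Since $|\psi_r'|\ge w_r/e$, the right side of~\eqref{eq:two} is at most $t$ on a set of measure at most $4et/w_r$. Its integral over $I$ is therefore at least
\[
\int_0^\infty\big(|I|-4et/w_r\big)^+dt=\frac{w_r|I|^2}{8e}.
\]
The density of $y_r$ is between $1$ and $2$. Hence $x_{ur}\le2\Ec[|I|]$, and the event that $r$ is the best available neighbor of $u$ contributes at least $w_r\Ec[|I|^2]/(8e)\ge w_rx_{ur}^2/(32e)$ to $\Ec[\sigma_u+d_u]$. For a fixed $u$ these events are disjoint. Summing over $r$ and $u$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:intwp}
If $\eps\le\delta^3/D^2$, then Algorithm~\ref{alg:int} is well-priced.
\end{lemma}

\begin{proof}
We begin with~\eqref{eq:P1}. Let $r$ be the partner of $u$. We always have $\psi_r(\ell_r)\le\tau_u\le\alpha_u+d_u$. If $u$ is not diverted, then also $\psi_r(\ell_r)\le\min\{\tau_u,a_u\}=\alpha_u-\sigma_u$. Therefore,
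\[
V\le\sum_u\Ec\big[(1-\eps)(\alpha_u-\sigma_u)+\eps(\alpha_u+d_u)\big]\le U+\eps U+2\eps^2\OPT-S+\eps(S+T).
\]
Let $\kappa=100\eps D\le1/2$. By Lemma~\ref{lem:stable},
\[
S-\eps(S+T)-\eps DQ\ \ge\ S-\kappa(S+T)\ \ge\ S/2-\kappa\sqrt{2S\cdot\OPT}\ \ge\ -\kappa^2\OPT .
\]
Since $\kappa^2+2\eps^2\le(10^4\delta^3+2\eps)\eps\le\delta\eps$, Inequality~\eqref{eq:P1} follows.

For~\eqref{eq:P2}, we bound the probability that $r$ is picked and not taken. The event $y_r>1-\delta$ has probability $\delta+s_r$. Condition on this event and on $u$ being diverted. Then $y_r$ is uniform in $[1-\delta,1]$ and independent of $\ell_r$. By Lemma~\ref{lem:mono} and~\eqref{eq:level}, diverting $u$ can only decrease $\ell_r$. So $r$ is not taken with conditional probability at least $1-f_r$.

Under the same conditioning, the variables $q_{ur'}$ for $r'\ne r$ are independent, and their sum has mean at most $1-\delta$. Each of them, and also $q_{ur}$, is at most $1/(\delta D)\le\delta^3$. So the sum has variance at most $\delta^3$. By Chebyshev's inequality, $\sum_{r'\in R}q_{ur'}>1$ with probability at most $\delta^3/(\delta/2)^2=4\delta$. We conclude that
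\[
\Pr[u\text{ picks }r\text{, and }r\text{ is not taken}]\ge\eps z_{ur}(1-\delta)(1-f_r-4\delta)\ge\eps z_{ur}(1-f_r-5\delta).
\]
Two distinct vertices $u$ and $v$ both pick $r$ with probability at most $\eps^2z_{ur}z_{vr}/\delta$. By Bonferroni's inequality, $r$ is picked and not taken with probability at least $(1-f_r-5\delta)o_r-o_r^2/\delta$. The taken vertices contribute $X$, and~\eqref{eq:P2} follows.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:int}
There is an absolute constant $c>0$ such that Algorithm~\ref{alg:int}, with suitable parameters, is $(1-1/e+c\rho^2)$-competitive for vertex-weighted matching with a $\rho$-sample. In particular, it is $(1-1/e+cp^2)$-competitive in the $\AOS p$ model for every $p\in(0,1)$.
\end{theorem}

\begin{proof}
Take $D=\lceil\delta^{-4}/\rho\rceil$ and $\eps=\delta^3/D^2=\Omega(\rho^2)$. Then $\gamma\le\delta^4$ and~\eqref{eq:par} holds. Apply Lemmas~\ref{lem:intwp} and~\ref{lem:aware}.
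\end{proof}

\begin{corollary}
Vertex-weighted matching has a $(1-1/e+c)$-competitive algorithm in the two-faced model, and a single-sample prophet inequality with the same ratio. The arrival order may depend on both the sample and the realized graph.
\end{corollary}

\section{Fractional Allocation in the AOS\texorpdfstring{$p$}{p} Model}\label{sec:frac}

Besides matching, fractional allocation contains the following two problems. In fractional AdWords with budgets $w_r$ and bids $b_{ur}$, we take $K_u=\{(b_{ur}t_r/w_r)_r:t\ge0,\ \sum_rt_r\le1\}$.

In fractional edge-weighted matching with free disposal, each offline vertex keeps the heaviest unit of mass assigned to it. Suppose that the weights come from a known set $\omega_1<\dots<\omega_k$, and let $\omega_0=0$. Replace $r$ by copies $(r,j)$ of weight $\omega_j-\omega_{j-1}$, and let mass on an edge of weight $\omega_i$ load all copies with $j\le i$. Then $K_u$ is the down-closure of the load vectors that $u$ can produce. Our bounds do not depend on $k$.

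Let $\Lambda_r$ be the inverse of $\Phi_r$, extended by $\Lambda_r(t)=1$ for $t>1$. In Algorithm~\ref{alg:frac}, a $(1-\eps)$-fraction of each vertex buys at the current prices, and the rest follows its proposal.

\begin{algorithm}[h]
\caption{Sample-Based Water-Filling}\label{alg:frac}
Compute $s_r$ from $H$, and set $t_r\leftarrow0$ for all $r\in R$\;
\For{each arriving vertex $u$}{
Choose $x_u\in(1-\eps)K_u$ that maximizes the utility $\sum_rw_r\int_{t_r}^{t_r+x_{ur}}\big(1-g(\Lambda_r(t))\big)dt$, and has $t_r+x_{ur}\le1$ for all $r$\;
$t_r\leftarrow t_r+x_{ur}$ for all $r$\;
Output $\xi_u=x_u+\eps z_u$\;
}
\end{algorithm}

The integrand vanishes for $t\ge1$ and $K_u$ is down-closed, so some maximizer satisfies $t_r+x_{ur}\le1$. By convexity, $\xi_u\in K_u$. The level of $r$ at any time is $\Lambda_r(t_r)$, and $\ell_r$ denotes its final value. Thus $x$ is a solution with $\bar x_r=\Phi_r(\ell_r)$, and $U$ is the sum of the utilities.

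\begin{lemma}\label{lem:fracwp}
Algorithm~\ref{alg:frac} is well-priced.
\end{lemma}

\begin{proof}
Fix $u$, and let $\pi$ be the gradient of its utility at $x_u$. Levels never decrease, so $\pi_r\ge w_r(1-g(\ell_r))$. By first-order optimality, $\pi\cdot x_u\ge(1-\eps)\,\pi\cdot x_u^*$. On $[0,1]$, the function $g\circ\Lambda_r$ has slope at least $1/(2e)$. So the utility of $u$ is at least $\pi\cdot x_u+\sum_rw_rx_{ur}^2/(4e)$. Summing over $u$,
\[
U\ge(1-\eps)V+Q/(4e).
\]
In particular, $\eps V\le\eps U/(1-\eps)\le\eps U+2\eps^2\OPT$. As $\eps D\le1/(4e)$ and $2\eps\le\delta$, we obtain~\eqref{eq:P1}.

The final load of $r$ is $\bar x_r+o_r$, and $1-\bar x_r\ge1-\ell_r\ge\delta(1-f_r)$. Hence
\[
\min\{1,\bar x_r+o_r\}-\bar x_r\ge(1-f_r)\min\{o_r,\delta\}\ge(1-f_r)o_r-o_r^2/\delta,
\]
which gives~\eqref{eq:P2}.
\end{proof}

\begin{theorem}\label{thm:frac}
There is an absolute constant $c>0$ such that Algorithm~\ref{alg:frac}, with suitable parameters, is $(1-1/e+c\rho)$-competitive for fractional allocation with a $\rho$-sample. In particular, it is $(1-1/e+cp)$-competitive in the $\AOS p$ model.
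\end{theorem}

\begin{proof}
Take $D=\lceil\delta^{-4}/\rho\rceil$ and $\eps=\delta^3/D$, and apply Lemmas~\ref{lem:fracwp} and~\ref{lem:aware}.
\end{proof}

\section{Unweighted Matching with a Fixed Arrival Order}\label{sec:obl}

In this section we consider unweighted matching in the $\AOS p$ model with a \emph{fixed order}. The adversary orders $L$ before $H$ is drawn, and $O$ arrives in the induced order. The algorithm does not know this order, even on $H$.

We use the same two algorithms with a much smaller $D$. The forecast of an individual vertex is then far from its demand, and Lemma~\ref{lem:aware} no longer applies. We bound $\E[\Psi]$ instead by showing that moving one vertex from $O$ to $H$ has little effect on which offline vertices sell out.

Assume that $p\le1/2$, that~\eqref{eq:par} holds, and that $\gamma\ge1/\delta$. Let $P(v)$ be the support of $z_v$. It consists of the first $D$ open neighbors of $v$, or all of them if there are fewer. One proposal from the sample now closes a vertex. So $s_r=\eta$ on the set $F$ of vertices that get such a proposal, and $s_r=0$ elsewhere.

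Fix $u\in L$, and fix which of the other vertices are in $H$. We compare the input in which $u\in O$ with the input in which $u\in H$, and mark the quantities of the latter with a prime. The set $P(u)$ is the same in both inputs, and so is the order of the other online vertices. Let $m_u=\sum_rx_{ur}$ in the first input.

\begin{lemma}\label{lem:closed}
$F\subseteq F'$ and $|F'\setminus F|\le|P(u)|$.
\end{lemma}

\begin{proof}
Follow the closed sets $C$ and $C'$ in the order of the indices. Right after $u$, we have $C'=C\cup P(u)$. Suppose that $C\subseteq C'$ before a later sampled vertex $v$. A vertex among the first $D$ elements of $N(v)\setminus C$ is either in $C'$ or among the first $D$ elements of $N(v)\setminus C'$. So the inclusion is preserved. Also, $v$ adds no more elements to $C'$ than to $C$, so $|C'|-|C|$ does not grow.
\end{proof}

\begin{lemma}\label{lem:swap}
For both algorithms, $\sum_{r\in P(u)}(f_r-f'_r)\le(m_u+4\eta|P(u)|)/\delta$.
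\end{lemma}

\begin{proof}
Consider Algorithm~\ref{alg:int} first. Draw $Y_r$ uniformly from $[0,1]$ and $\tilde Y_r$ uniformly from $[1-\delta,1]$. Set $y_r=Y_r$ if $Y_r\ge s_r$, and $y_r=\tilde Y_r$ otherwise. Then $y_r$ has distribution function $\Phi_r$, and
\[
\delta f_r=\Pr[Y_r>1-\delta\text{ and }r\text{ is taken}].
\]
Use the same $Y$, $\tilde Y$ and diversions for both inputs. Then $\delta\sum_r|f_r-f'_r|$ is at most the expected size of the symmetric difference between the two sets of taken vertices.

We pass from one run to the other by deleting $u$ and then changing ranks one at a time. By Lemma~\ref{lem:mono}, deleting $u$ changes the taken set by at most one element. It changes nothing unless $u$ takes a vertex, which has probability $m_u$. Changing a rank amounts to deleting an offline vertex and inserting it again. Each of these two operations affects that vertex and at most one other. By Lemma~\ref{lem:closed}, the expected number of changed ranks is $\eta|F'\setminus F|\le\eta|P(u)|$. This proves the claim for Algorithm~\ref{alg:int}.

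Now consider Algorithm~\ref{alg:frac}. In unweighted matching, each arriving vertex has a water level $\lambda\le1$, and it raises to $\lambda$ every neighbor whose level is lower. It buys a total mass of exactly $1-\eps$ if $\lambda<1$, and at most $1-\eps$ otherwise. For the current levels $\ell_r$ and $\ell'_r$ of the two runs, let
\[
\Delta^+=\sum_r\big(\Phi_r(\ell_r)-\Phi_r(\ell'_r)\big)^+,\qquad\Delta^-=\sum_r\big(\Phi_r(\ell'_r)-\Phi_r(\ell_r)\big)^+ .
\]
Both are measured with the functions $\Phi_r$ of the first input. Initially $\Delta^+=0$, as $s_r\le s_r'$. The arrival of $u$ increases $\Delta^+$ by at most $m_u$.

Consider any other arrival, with water levels $\lambda$ and $\lambda'$. If $\lambda\le\lambda'$, then a vertex with $\ell_r>\ell'_r$ after this step was not raised in the first run. So $\Delta^+$ does not increase. If $\lambda'<\lambda$, then $\Delta^-$ does not increase for the same reason, and the second run buys at least as much mass as the first. Since $\Phi_r'-\Phi_r=(s'_r-s_r)(f-1)$, the difference $\Delta^+-\Delta^-$ grows by at most the increase in $\sum_r(s'_r-s_r)f(\ell'_r)$. Hence so does $\Delta^+$.

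At the end, $\Delta^+\le m_u+\sum_r(s_r'-s_r)\le m_u+\eta|P(u)|$. The claim follows because $\Phi_r$ has slope at least $1$, and $f$ is non-decreasing with slope at most $1/\delta$.
\end{proof}

\begin{theorem}\label{thm:obl}
There is an absolute constant $c>0$ such that the following holds for unweighted matching in the $\AOS p$ model with a fixed order, for every $p\in(0,1)$. With suitable parameters, Algorithm~\ref{alg:int} is $(1-1/e+cp^{2/3})$-competitive, and Algorithm~\ref{alg:frac} is $(1-1/e+c\sqrt p)$-competitive.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:int} and~\ref{thm:frac}, we may assume that $p$ is below a sufficiently small absolute constant. Let $j=2$ for Algorithm~\ref{alg:int} and $j=1$ for Algorithm~\ref{alg:frac}. Take
\[
D=\lceil\rho^{-1/(j+1)}\rceil,\qquad\eps=\delta^3/D^j=\Omega(p^{j/(j+1)}).
\]
Then $\eta=\delta^3/(\rho D^{j+1})\le\delta^3$, and for small $p$ we have $D\ge\delta^{-4}$ and $\gamma\ge1/\delta$. So the assumptions of this section hold, and the algorithm is well-priced by Lemma~\ref{lem:intwp} or Lemma~\ref{lem:fracwp}.

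A vertex $u$ contributes $\frac1D\sum_{r\in P(u)}f_r$ to $\Psi$ if it is online, and $-\frac1{\rho D}\sum_{r\in P(u)}f'_r$ if it is sampled. Since $p/\rho=1-p$, Lemma~\ref{lem:swap} gives
\[
\E[\Psi]=\frac{1-p}{D}\sum_{u\in L}\E\Big[\sum_{r\in P(u)}(f_r-f'_r)\Big]\le\frac1{\delta D}\,\E\Big[\sum_{u\in O}\big(m_u+4\eta|P(u)|\big)\Big]=\frac{\E[X]}{\delta D}+\frac{4\eta}{\delta}\E[W].
\]
This is at most $4\delta\,\E[\OPT+W]$, and Lemma~\ref{lem:main} completes the proof.
\end{proof}

Each edge of a maximum matching on $L\cup R$ survives the sampling with probability $1-p$. For small $p$ we have $(1-p)(\Gamma+cp^{2/3})>\Gamma$, which gives the following.

\begin{corollary}
There are constants $p,c'>0$ such that, with a fixed order, the expected size of the matching of Algorithm~\ref{alg:int} is at least $1-1/e+c'$ times the size of a maximum matching in the entire graph, including the sampled vertices.
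\end{corollary}

Finally, we show that the fractional bound is tight.

\begin{theorem}\label{thm:upper}
Every algorithm for unweighted matching in the $\AOS p$ model, integral or fractional, has competitive-ratio at most $1-1/e+4\sqrt p$, even with a fixed order. Hence, the optimal competitive-ratio for fractional matching with a fixed order is $1-1/e+\Theta(\sqrt p)$.
\end{theorem}

The proof is in Appendix~\ref{apx}.

\section{Discussion}

We have shown that a sample of any positive rate suffices to beat $1-1/e$ under adversarial arrivals, and we have found the order of the gain for fractional matching with a fixed order. The other three lower bounds in Table~\ref{tab} do not match the upper-bound.

The gap between our integral and fractional bounds comes from the square root in Lemma~\ref{lem:stable}. It would be interesting to find a variant of \Ranking{} whose surplus is linear in $Q$, as it is for water-filling. We also do not know whether an adversary who sees the sample can force a gain of $o(\sqrt p)$. Finally, our analysis is aimed at small $p$ and gives only a tiny improvement at $p=1/2$. Determining the best ratio there, and in the single-sample prophet inequality setting, remains open.

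\begin{thebibliography}{99}\small
\bibitem{ABHHMS} H.~Abdi, K.~Banihashem, M.~Hajiaghayi, Z.~Huang, D.~Mittal and S.~Singla. As easy as rank one: Optimal algorithms for matroid secretary and single-sample matroid prophet. arXiv:2611.08869, 2026.
\bibitem{AGKM} G.~Aggarwal, G.~Goel, C.~Karande and A.~Mehta. Online vertex-weighted bipartite matching and single-bid budgeted allocations. SODA, 2011.
\bibitem{AKW} P.~Azar, R.~Kleinberg and S.~M.~Weinberg. Prophet inequalities with limited information. SODA, 2014.
\bibitem{CD} S.~Chawla and T.~Dang. Single-sample prophet inequalities: A combinatorial to single-item reduction. arXiv:2610.03660, 2026.
\bibitem{CHS} Z.~Chen, Z.~Huang and E.~Sun. Stochastic online correlated selection. FOCS, 2024.
\bibitem{CJS} D.~Choo, B.~Jin and Y.~Shin. Learning-augmented online bipartite fractional matching. 2025.
\bibitem{CCFOT} J.~Correa, A.~Cristi, L.~Feuilloley, T.~Oosterwijk and A.~Tsigonias-Dimitriadis. The secretary problem with independent sampling. SODA, 2021.
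\bibitem{DJK} N.~Devanur, K.~Jain and R.~Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. SODA, 2013.
\bibitem{DFM} P.~D\"utting, M.~Feldman and M.~Molina. Optimal online stochastic matching. arXiv:2610.19866, 2026.
\bibitem{DKLRS} P.~D\"utting, T.~Kesselheim, B.~Lucier, R.~Reiffenh\"auser and S.~Singla. Online combinatorial allocations and auctions with few samples. FOCS, 2024.
\bibitem{EFFS} A.~Eden, M.~Feldman, A.~Fiat and K.~Segal. An economics-based analysis of RANKING for online bipartite matching. SOSA, 2021.
\bibitem{EKM} H.~Esfandiari, N.~Korula and V.~Mirrokni. Allocation with traffic spikes: Mixing adversarial and stochastic models. ACM Trans.\ Economics and Computation, 2018.
\bibitem{FSW} M.~Faw, S.~Singla and Y.~Wang. Online allocation using few samples. arXiv:2609.17343, 2026.
\bibitem{Feige} U.~Feige. Tighter bounds for online bipartite matching. arXiv:1812.11774.
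\bibitem{FKMMP} J.~Feldman, N.~Korula, V.~Mirrokni, S.~Muthukrishnan and M.~P\'al. Online ad assignment with free disposal. WINE, 2009.
\bibitem{FMMM} J.~Feldman, A.~Mehta, V.~Mirrokni and S.~Muthukrishnan. Online stochastic matching: Beating $1-1/e$. FOCS, 2009.
\bibitem{GSW} R.~Ghuge, S.~Singla and Y.~Wang. Single-sample and robust online resource allocation. STOC, 2025.
\bibitem{HTWZ} Z.~Huang, Z.~G.~Tang, X.~Wu and Y.~Zhang. Online vertex-weighted bipartite matching: Beating $1-1/e$ with random arrivals. ACM Trans.\ Algorithms, 2019.
\bibitem{KalP} B.~Kalyanasundaram and K.~Pruhs. An optimal deterministic algorithm for online $b$-matching. Theoretical Computer Science, 2000.
\bibitem{KNR20} H.~Kaplan, D.~Naori and D.~Raz. Competitive analysis with a sample and the secretary problem. SODA, 2020.
\bibitem{KNR22} H.~Kaplan, D.~Naori and D.~Raz. Online weighted matching with a sample. SODA, 2022. arXiv:2104.05771.
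\bibitem{KMT} C.~Karande, A.~Mehta and P.~Tripathi. Online bipartite matching with unknown distributions. STOC, 2011.
\bibitem{KVV} R.~Karp, U.~Vazirani and V.~Vazirani. An optimal algorithm for on-line bipartite matching. STOC, 1990.
\bibitem{KP} N.~Korula and M.~P\'al. Algorithms for secretary problems on graphs and hypergraphs. ICALP, 2009.
\bibitem{KPSSV} R.~Kumar, M.~Purohit, A.~Schild, Z.~Svitkina and E.~Vee. Semi-online bipartite matching. ITCS, 2019.
\bibitem{MNS} M.~Mahdian, H.~Nazerzadeh and A.~Saberi. Online optimization with uncertain information. ACM Trans.\ Algorithms, 2012.
\bibitem{MY} M.~Mahdian and Q.~Yan. Online bipartite matching with random arrivals: An approach based on strongly factor-revealing LPs. STOC, 2011.
\bibitem{MSVV} A.~Mehta, A.~Saberi, U.~Vazirani and V.~Vazirani. AdWords and generalized online matching. J.~ACM, 2007.
\bibitem{TWW} Z.~G.~Tang, J.~Wu and H.~Wu. (Fractional) online stochastic matching via fine-grained offline statistics. STOC, 2022.
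\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{thm:upper}}\label{apx}

The bound is trivial for $p>1/2$, so let $p\le1/2$. We use the triangular graph of Karp et al.~\cite{KVV} (see also~\cite{Feige}), with a size at which the sample is usually empty. Let $n=\lceil1/\sqrt p\,\rceil\le2/\sqrt p$, and let $r_1,\dots,r_n$ be a uniformly random ordering of $R$. The vertices of $L$ are ordered $u_1,\dots,u_n$, and $N(u_i)=\{r_i,\dots,r_n\}$. Every subset of $L$ can be fully matched, so $\E[\OPT]=(1-p)n\ge n/2$ for every ordering of $R$.

Condition on $H=\emptyset$, and let $j\ge i$. Given everything that the algorithm has seen when $u_i$ arrives, $r_j$ is uniformly distributed in $N(u_i)$. So the expected mass sent from $u_i$ to $r_j$ is at most $1/(n-i+1)$. The expected contribution of $r_j$ to $\ALG$ is therefore at most $\varphi(j/n)$, where $\varphi(t)=\min\{1,-\ln(1-t)\}$ and $\varphi(1)=1$. The function $\varphi$ is non-decreasing, takes values in $[0,1]$, and has integral $\Gamma$. Thus
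\[
\E[\ALG\mid H=\emptyset]\le\sum_{j=1}^n\varphi(j/n)\le\Gamma n+1 .
\]
The event $H\neq\emptyset$ has probability at most $np$, and we always have $\ALG-\Gamma\,\OPT\le n/e$. Hence $\E[\ALG-\Gamma\,\OPT]\le1+n^2p/e$, and the same holds for some fixed ordering of $R$. For that ordering,
\[
\frac{\E[\ALG]}{\E[\OPT]}\le\Gamma+\frac2n+\frac{2np}{e}\le\Gamma+\Big(2+\frac4e\Big)\sqrt p\le\Gamma+4\sqrt p .
\]
The second statement of the theorem follows by combining this with Theorem~\ref{thm:obl}.\qed

\end{document}
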